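\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\title{Counting Triangulations of a Fixed 3-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use normal surfaces to compare the numbers of triangulations of different $3$-manifolds. First, we show that the question whether this number is exponentially bounded has the same answer for every compact $3$-manifold. Gromov's question in dimension three is thus equivalent to its special case for the $3$-sphere, and hence to the counting problems for nuclei and for special spines of the $3$-ball. Second, we establish the geometric facts behind this equivalence. Although the relevant normal surfaces can be exponentially large, a nonseparating sphere of least weight has a dual knot of linear length, and suitably chosen fibers and tori contain graphs of linear size along which the manifold can be simplified.
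\end{abstract}

\section{Introduction}

By Tutte's census \cite{Tutte} and its extensions to higher genus, a fixed surface has exponentially many triangulations as a function of the number of triangles. In three dimensions the count over all topologies is superexponential \cite{ADJ,CP}, so the model of dynamical triangulations is defined by fixing a manifold $M$. Its partition function converges for some value of the cosmological constant precisely when $M$ has at most exponentially many triangulations. Whether this is so was asked by Ambj{\o}rn, Durhuus, and J\'onsson \cite{ADJ}, and by Gromov \cite{Gromov} for a compact manifold of any dimension.

Most work on the question concerns spheres. Exponential bounds are known for locally constructible and $2$-LC triangulations \cite{DJ,BZ,BP}. Collet, Eckmann, and Younan \cite{CEY} reduced the problem for $S^3$ to counting nuclei. Durhuus and Pavelka \cite{DP} recently showed that it is also equivalent to counting one-vertex triangulations of $S^3$, or special spines of $B^3$. Adiprasito, Lackenby, Souto, and Yashfe \cite{ALSY} translated the problem for homology spheres into one about graphs. These reductions do not address the dependence on $M$. Connected sums show that every $3$-manifold has essentially at least as many triangulations as $S^3$. To our knowledge, it has remained possible that the $3$-torus or a hyperbolic manifold has superexponentially many while $S^3$ does not.

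The main result of this paper rules this out. Let $t_N(M)$ be the number of triangulations of $M$ with at most $N$ tetrahedra. We prove that every compact $3$-manifold $M$ admits a constant $C$ with
\[
t_N(M)\le C^N\,t_{CN}(S^3)\qquad\text{for all }N.
\]
Hence either all compact $3$-manifolds satisfy an exponential bound, or none does. We do not prove the bound itself.

The strategy is to turn a triangulation of $M$ into one of $S^3$ without destroying its $1$-skeleton and at linear cost. The difficulty is that a given surgery link in $M$ bears no evident relation to the triangulation. Cutting along surfaces does not help directly either, since normal surfaces can be exponentially large \cite{HST}. A key step is therefore to find \emph{small graphs inside large surfaces}, and to modify the manifold only near these graphs.

The closest precedent is Lackenby's theorem that a triangulated solid torus has a core curve of linear length \cite{La14}, extended to lens spaces by Lackenby and Schleimer \cite{LS}. Like them, we use the parallelity bundle of \cite{La09}. We also borrow the mod $3$ argument of Minkowski and Serre, the splitting of codimension-one cycles into level sets \cite{Federer}, the theory of cross-sections \cite{Fried,Thurston}, and nested sequences of subsurfaces as in \cite{BCSZ}. The passage to arbitrary manifolds rests on geometrization and the virtual fibering theorems.

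The paper has five further sections. Section~\ref{sec:prelim} fixes terminology and recalls the results we need. In Section~\ref{sec:count}, we set up the counting and derive the main result (Theorem~\ref{thm:main}) from three reductions. These are proved in Section~\ref{sec:spheres} for nonseparating spheres, in Section~\ref{sec:bundles} for surface bundles, and in Section~\ref{sec:graph} for graph manifolds.

\section{Preliminaries}\label{sec:prelim}

We follow \cite{Hatcher,AFW} for $3$-manifolds and \cite{Matveev} for normal surfaces. Manifolds are compact, and those whose triangulations we count are connected. We write $M|F$ for $M$ cut along a surface $F$.

\paragraph{Triangulations and their number.}
Triangulations are simplicial and are counted up to combinatorial isomorphism. The $1$-skeleton of $T$ is $T^{(1)}$. For a class $\cM$ of $3$-manifolds, $t_N(\cM)$ is the number of triangulations of its members with at most $N$ tetrahedra. These triangulations have \emph{exponential size} if $t_N(\cM)\le C^N$ for some $C$.

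\begin{definition}
We write $\cM\preceq\cM'$ if there is an integer $C$ such that $t_N(\cM)\le C^N t_{CN}(\cM')$ for all $N$.
\end{definition}

This relation is transitive, and a finite union of classes $\preceq\cM'$ is again $\preceq\cM'$. We identify a manifold with the class consisting of it alone.

\paragraph{Bundles and finite covers.}
A \emph{bundle} is an orientable $3$-manifold fibering over the circle. A manifold is \emph{virtually fibered} if some finite cover is a bundle.

\begin{definition}
A closed bundle $M$ is \emph{pure of genus $g\ge1$} if it has a connected fiber of genus $g$ and $\dim H_1(M;\Z/3)=2g+1$. A closed orientable irreducible manifold is \emph{plain} if it is
\begin{compactenum}
\item a circle bundle over an orientable surface of genus at least two, or
\item a manifold with at least one JSJ torus, all of whose JSJ pieces are products $\Sigma\times S^1$ with $\chi(\Sigma)<0$.
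\end{compactenum}
\end{definition}

In a pure bundle of genus $g$, every fiber has genus at least $g$. The monodromy of every fiber of genus $g$ acts trivially on homology mod $3$. Every closed bundle other than $S^2\times S^1$ has a pure cyclic cover, of degree bounded in terms of the genus. We let
\[
\cB(g_1,\dots,g_r;m)
\]
be the class of connected sums of $r$ pure bundles of genera $g_1,\dots,g_r$ and $m$ copies of $S^2\times S^1$.

\begin{theorem}\label{thm:known}
The following are known.
\begin{compactenum}
\item Every closed orientable prime $3$-manifold has a finite cover that is $S^3$, a bundle, or plain. This follows from geometrization and \cite{Agol,PW,KL}; see \cite{AFW}.
\item Every orientable irreducible graph manifold with nonempty boundary is virtually fibered \cite{WY}.
\item If an orientation-preserving homeomorphism of a closed orientable surface acts trivially on homology mod $3$ and preserves a system of disjoint, nonisotopic essential curves, then it preserves each curve and its orientation \cite{Ivanov}.
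\end{compactenum}
\end{theorem}

Covers of prime summands can be combined. Given a finite cover of each summand of $M$, take disjoint copies to equalize the degrees, and glue along the preimages of the connecting spheres. A component of the result is a finite cover of $M$. It is a connected sum of copies of the given covers and of $S^2\times S^1$.

\paragraph{Surface systems.}
Let $M$ be closed and orientable. A \emph{splitting system} is a finite union of disjoint spheres such that cutting along it and capping with balls leaves irreducible manifolds, the \emph{pieces}. Let $F\subset M$ be a closed orientable $\pi_1$-injective surface with components $F_i$ of positive genus. Surgery along innermost disks makes a splitting system disjoint from $F$, and from any given $\pi_1$-injective annulus in $M|F$. We call $F$ a \emph{surface system} if the $F_i$ lie in distinct pieces $M_i$.

The homeomorphism types of the pairs $(M_i,F_i)$ form the \emph{type} of $F$. As in the uniqueness proof for prime decompositions, any two splitting systems disjoint from $F$ are related by adding and deleting spheres disjoint from $F$. So the type does not depend on the splitting system. Nor does it change when a disk of $F$ is exchanged for a disk in $M|F$ with the same boundary: after adding a parallel copy of their union to the splitting system, the exchange is an isotopy in $M_i$.

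\paragraph{Normal surfaces, tiles, and guts.}
Let $T$ be a triangulation of a closed orientable $M$, with $N$ tetrahedra. The \emph{weight} $w(F)$ of a surface transverse to $T^{(1)}$ is its number of intersection points with $T^{(1)}$. Normalization uses only isotopies and disk exchanges. Hence a surface system of least weight in its type can be made normal without changing these points.

Let $F$ be a cooriented normal surface. Its cells are normal disks, normal arcs, and \emph{vertices}, the points of $F\cap T^{(1)}$. The simplices of $T$ thicken to a handle decomposition of $M$, which cuts $F$ into disks, one for each cell. We call these disks \emph{tiles}. At most three tiles meet at a point, so every union of tiles is a subsurface. The sides of the tiles miss $T^{(1)}$.

The boundary of $M|F$ consists of two copies $F_+$ and $F_-$ of $F$. A cell of $F_\pm$, or its tile, is \emph{parallel} if on that side it faces another cell of the same normal type in the same simplex. The part of the handle between two such tiles is a product. These products form an $I$-bundle $P\subset M|F$, the \emph{parallelity bundle} \cite{La09}. The closure $Q$ of its complement is the \emph{guts}. The intersection $P\cap Q$ consists of \emph{frontier annuli}, which miss $T^{(1)}$.

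The union of the parallel tiles is the \emph{parallel region}. Exchanging the ends of the fibers of $P$ gives an involution $\iota$ of it, which takes each tile to a tile disjoint from it in $F$. Where $\iota$ maps $F_+$ to $F_-$, it preserves the orientation of $F$. We use three elementary facts.
\begin{compactitem}
\item Only $O(N)$ tiles of $F_+\cup F_-$ are not parallel, at most two for each normal type.
\item The faces of a parallel cell are parallel. Thus every component of the parallel region contains a vertex.
\item A frontier annulus can therefore be pushed through $P$ across exactly one vertical segment of $T^{(1)}$. Each of its boundary curves then crosses one vertex. We call this a \emph{finger move}.
\end{compactitem}
A curve or subsurface in $F$ is \emph{essential} if it carries a loop that is nontrivial in $F$.

\section{Counting via short graphs}\label{sec:count}

We first show that, for counting purposes, only the $1$-skeleton of a triangulation has to be preserved. We then state and prove the main theorem, assuming the reductions of the later sections. Implicit constants depend only on the class of manifolds under consideration.

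\subsection{From graphs to triangulations}

Call a triangulation \emph{tame} if each edge lies in at most nine tetrahedra.

\begin{lemma}\label{lem:graph}
Let $\cM$ be a class of closed manifolds. Suppose that for every tame triangulation $T$ of a member of $\cM$, with $N$ tetrahedra, some member of $\cM'$ has a triangulation $T^*$ with $O(N)$ tetrahedra whose $1$-skeleton contains a subdivision of $T^{(1)}$. Then $\cM\preceq\cM'$.
\end{lemma}

\begin{proof}
Let $T_0$ be any triangulation of a member of $\cM$, with $n$ tetrahedra. Triangulate each polygon of its dual cell complex by a zigzag of diagonals, and cone the boundary of each dual $3$-cell. This gives a simplicial triangulation $T$ with at most $12n$ tetrahedra. In the boundary of a dual $3$-cell, a vertex meets three edges and at most six diagonals. So cone edges lie in at most nine tetrahedra, and the other edges lie in at most six. Thus $T$ is tame.

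The graph $T^{(1)}$ contains the $4$-regular dual graph of $T_0$. That graph is therefore determined by $T^*$ and a subset of its $O(n)$ edges. Finally, $T_0$ is determined by its dual graph and one of six gluing maps for each of the $2n$ edges.
\end{proof}

\begin{lemma}\label{lem:cover}
If every member of a class $\cM$ of closed manifolds has a cover of degree at most $d$ in $\cM'$, then $\cM\preceq\cM'$.
\end{lemma}

\begin{proof}
Lift a triangulation with $N$ tetrahedra, and mark the flags lying over one chosen flag. There are polynomially many possible markings of a given lift. The projection commutes with the four involutions that change one face of a flag, and these act transitively. Hence the marking determines all fibers of the projection, and with them the original triangulation.
\end{proof}

From now on $T$ is a tame triangulation with $N$ tetrahedra of a closed orientable manifold $M$. A graph in a normal surface $F$ is \emph{short} if it consists of sides of $O(N)$ tiles. A graph \emph{fills} a component of $F$ if its complement there is an open disk.

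\begin{lemma}\label{lem:subdivide}
Given $O(N)$ tiles of $F$, there is a subdivision of $T$ with $O(N)$ tetrahedra in which these tiles, all adjacent tiles, and the guts are subcomplexes.
\end{lemma}

\begin{proof}
Since $T$ is tame, only $O(N)$ normal disks meet these sets. Cut $M$ along those disks, the triangles of $T$, and the boundaries of the handles. The resulting regular cell decomposition has $O(N)$ edges, each lying in boundedly many $2$-cells. Its barycentric subdivision has four tetrahedra for each incidence of an edge with a $2$-cell.
\end{proof}

\begin{lemma}\label{lem:operations}
Each of the following operations on a triangulated orientable $3$-manifold multiplies the number of tetrahedra by at most a constant, and only subdivides the part that is kept:
\begin{compactenum}
\item removing a thin regular neighborhood of a simplicial graph;
\item gluing two copies by the identity along a simplicial subsurface of the boundary;
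\item attaching a $2$-handle along a simplicial curve, or a ball along a boundary sphere;
\item Dehn surgery on a simplicial knot, along a suitable longitude or along the slope of a simplicial annulus of which it is the core.
\end{compactenum}
\end{lemma}

\begin{proof}
For 1 and 2, subdivide barycentrically twice. For 3, a ball is a cone on its boundary. The boundary of a $2$-handle is a derived neighborhood of the curve together with two cones. Operation 4 combines 1 and 3, once the slope is simplicial on the boundary torus. This is clear for the slope of an annulus. For a longitude, note that the meridian is simplicial. After two barycentric subdivisions, any nonseparating simplicial curve on an orientable surface is crossed exactly once by another one: join its two sides by a path in its complement.
\end{proof}

All graphs that we remove will miss $T^{(1)}$. A bounded number of these operations therefore produces a triangulation $T^*$ as in Lemma~\ref{lem:graph}.

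\subsection{Equivalent counting problems}

\begin{theorem}\label{thm:main}
Every compact $3$-manifold $M$ satisfies $M\preceq S^3\preceq M$. That is, for some $C=C(M)$ and all $N$,
\[
t_N(M)\le C^N t_{CN}(S^3)\qquad\text{and}\qquad t_N(S^3)\le C^N t_{CN}(M).
\]
\end{theorem}

The second inequality is elementary. For the first, Proposition~\ref{prop:graph} replaces plain summands by virtually fibered ones. Proposition~\ref{prop:bundles} then replaces bundles by copies of $S^2\times S^1$, and removes these by Proposition~\ref{prop:spheres}.

\begin{proof}
Form the connected sum of a triangulated $S^3$ with a fixed triangulation of $M$, along an interior tetrahedron. The sphere is recovered from a subset of the tetrahedra, so $S^3\preceq M$.

If $\partial M\ne\emptyset$, subdivide a triangulation of $M$ barycentrically and double it. It is recovered from a subset of the tetrahedra and one of at most $24$ colorings by dimension. So we may assume that $M$ is closed. By Lemma~\ref{lem:cover} and Theorem~\ref{thm:known}(1), we may further assume that $M$ is orientable and that each prime summand is a bundle or is plain.

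Proposition~\ref{prop:graph} gives $M\preceq\cM'$ for a finite class $\cM'$ of closed orientable manifolds whose prime summands are virtually fibered. Each member of $\cM'$ has a finite cover in some $\cB(g_1,\dots,g_r;m)$. Lemma~\ref{lem:cover} and Proposition~\ref{prop:bundles} now give $\cM'\preceq S^3$.
\end{proof}

\begin{corollary}\label{cor:equivalent}
The following are equivalent:
\begin{compactenum}
\item the triangulations of $S^3$ have exponential size;
\item the triangulations of some compact $3$-manifold have exponential size;
\item the triangulations of every compact $3$-manifold have exponential size;
\item for every $g$, the triangulations of all closed bundles of fiber genus at most $g$, taken together, have exponential size;
\item there are at most exponentially many nuclei;
\item there are at most exponentially many special spines of $B^3$.
\end{compactenum}
\end{corollary}

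\begin{proof}
Theorem~\ref{thm:main} shows that (1), (2), and (3) are equivalent, and (4) implies (2). Pure covers of bounded degree, Lemma~\ref{lem:cover}, and Proposition~\ref{prop:bundles} show that (1) implies (4). The equivalence of (1), (5), and (6) is part of the main theorem of \cite{DP}, which uses \cite{CEY}.
\end{proof}

\section{Nonseparating spheres}\label{sec:spheres}

We begin with the summands $S^2\times S^1$, which all our other constructions create. The following is an analogue for spheres of the core curve theorem of \cite{La14}.

\begin{theorem}\label{thm:core}
If $M$ contains a nonseparating sphere, then some subdivision of $T$ with $O(N)$ tetrahedra contains a simplicial knot that misses $T^{(1)}$ and is isotopic to a knot meeting an embedded sphere transversally in one point.
\end{theorem}

\begin{proof}
Let $S$ be a nonseparating sphere of least weight. Compressing such a sphere gives two spheres, one of them nonseparating, so we may take $S$ normal. Put $X=M|S$.

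Call two subsets of $S$ \emph{close} if they are joined by a path lying in at most two tiles. Two disjoint curves made of tile sides are close if they cobound an annulus of weight zero. Indeed, every tile of that annulus is adjacent to the tile of a vertex, so it touches one of the two curves, and the annulus is connected.

Suppose that the guts have a component $Q_0$ for which $Q_0\cap S_+$ and $Q_0\cap S_-$ are close in $S$. Join these sets by an arc through the interior of $Q_0$, and close it up by an arc in two tiles, avoiding $T^{(1)}$. By Lemma~\ref{lem:subdivide}, this gives the required knot. We assume that there is no such $Q_0$ and derive a contradiction.

\emph{Step 1: each frontier annulus cuts off a region.}
Let $A$ be a frontier annulus. Its two boundary curves are disjoint in $S$: this is automatic if they lie on the same side, and follows from our assumption otherwise. They divide $S$ into disjoint disks $D,D'$ and an annulus $A'$.

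We claim that the sphere $D\cup A\cup D'$ separates $M$. If $w(A')>0$, it is lighter than $S$, and the claim follows. If $w(A')=0$, the two curves are close, so they lie on the same side. No component of the parallel region on that side lies in $A'$, since $A'$ has no vertex. A finger move on $A$ therefore removes one vertex from each of $D$ and $D'$, and the claim follows again.

Let $Z_A$ be the side of this sphere not containing $A'$. It is a region of $X$ with boundary $D\cup A\cup D'$. In particular, $A$ separates $X$.

\emph{Step 2: the disks are light.}
In $S$, replace $D$ by $A\cup D'$, pushed slightly into $Z_A$. The new sphere is embedded and homologous to $S$, so it is nonseparating. Its weight is $w(S)-w(D)+w(D')$. Hence $w(D)\le w(D')$, and since the disks are disjoint,
\begin{equation}\label{eq:half}
w(D)\le w(S)/2.
\end{equation}
By symmetry the same holds for $D'$.

\emph{Step 3: the central component.}
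The components of $P$ and $Q$ are the nodes of a tree whose edges are the frontier annuli. Orient each edge $A$ away from $Z_A$, and let $X_0$ be a sink. Then $X$ is the union of $X_0$ and the regions $Z_A$ attached to it. So each of $C_\pm=X_0\cap S_\pm$ is a sphere with disjoint holes, and every hole is one of the disks of Step 1.

If $X_0\subset P$, then $\iota$ maps $C_+$ onto $C_-$. Extend it to an orientation-preserving homeomorphism of $S$ by mapping each hole $D$ to its partner $D'$. The extension has no fixed point, because $\iota$ displaces every tile and $D\cap D'=\emptyset$. This contradicts the Lefschetz theorem.

If $X_0\subset Q$, then $C_+$ and $C_-$ are connected and not close. Thus $C_-$ lies in a hole $D$ of $C_+$, and $C_+$ lies in a hole $E$ of $C_-$. These disks cover $S$ and overlap in an annulus, which has positive weight. So $w(D)+w(E)>w(S)$, contradicting \eqref{eq:half}.
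\end{proof}

\begin{proposition}\label{prop:spheres}
For every $m\ge0$ we have $\#^m(S^2\times S^1)\preceq S^3$.
\end{proposition}

\begin{proof}
Let $m\ge1$, and take the knot and the sphere of Theorem~\ref{thm:core}. A regular neighborhood of their union is a punctured $S^2\times S^1$, in which the knot is $\{\mathrm{pt}\}\times S^1$. Surgery along any longitude turns this neighborhood into a ball. Lemmas~\ref{lem:graph} and~\ref{lem:operations} give $\#^m(S^2\times S^1)\preceq\#^{m-1}(S^2\times S^1)$, and we conclude by induction.
\end{proof}

\section{Surface bundles}\label{sec:bundles}

In this section, we show that a well-chosen fiber contains either a short filling graph or a short curve fixed by the monodromy. Each of these allows us to simplify the manifold. The main step is to find a single essential curve of linear length.

\subsection{Systems of least weight}

The first lemma applies to all surface systems and will be used again in Section~\ref{sec:graph}.

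\begin{lemma}\label{lem:least}
Let $F$ be a normal surface system of least weight in its type. Let $W$ be an essential component of the parallel region on one side of $F_i$. Then, for a suitable splitting system, one of the following holds.
\begin{compactenum}
\item $W$ has an essential boundary curve, and the frontier annulus over it is not boundary-parallel in $M_i|F_i$.
\item $W$ is the complement of disjoint disks in $F_i$. The component of $P$ containing $W$ extends, by adding balls, to an $I$-bundle that is a component of $M_i|F_i$.
\end{compactenum}
\end{lemma}

\begin{proof}
Suppose that $W$ has an essential boundary curve, and choose a splitting system missing the frontier annulus $A$ over it. Assume that $A$ is parallel in $M_i|F_i$ to a boundary annulus $A'$. Exchanging $A'$ for $A$ preserves the type and lowers the weight by $w(A')$, so $w(A')=0$. Then $A'$ contains no component of the parallel region. After a finger move, $A$ is parallel to an annulus of weight two, and the exchange contradicts minimality.

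Otherwise all boundary curves of $W$ and of $\iota(W)$ are inessential. Since these subsurfaces are essential, each is the complement of disks in a boundary component of $M|F$. Each frontier annulus of their component of $P$ forms a sphere with two of these disks. Push these spheres off $P$ into the interior, and extend them to a splitting system. Capping them extends the $I$-bundle over a closed surface, which gives case 2.
\end{proof}

Now let $M\in\cB(g_1,\dots,g_r;m)$. A \emph{fiber system} is a cooriented surface system with $r$ components, in which $M_i$ is pure of genus $g_i$ and $F_i$ is a fiber of genus $g_i$. Different fibrations are allowed. Let $z_F$ be the vector of algebraic intersection numbers of $F$ with the oriented edges of $T$. Among the fiber systems of least weight, choose one maximizing the Euclidean norm of $z_F$, and make it normal. We call this system \emph{extremal}.

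Fix a component $F_i$ of an extremal system, with monodromy $\phi$. An incompressible annulus in $F_i\times I$ with both boundary curves at one end is boundary-parallel. So by Lemma~\ref{lem:least}, $\iota$ carries every essential component of the parallel region in $(F_i)_+$ to $(F_i)_-$. Let $h$ be the restriction of $\iota$ to these components, regarded as a partial map of $F_i$. It is injective and takes tiles to tiles. Since $\pi_1(F_i\times I)$ is a free factor of $\pi_1(M|F)$, it acts on homotopy classes of curves as $\phi$ does.

Let $B$ be a union of $O(N)$ tiles of $F_i$ that includes all nonparallel tiles of $(F_i)_+$. Define
\[
B_1=B,\qquad B_{j+1}=B\cup h^{-1}(B_j),
\]
where preimages are taken tile by tile. These sets increase, and $B_j$ has $O(jN)$ tiles. For an essential simple closed curve $c$,
\begin{equation}\label{eq:push}
c\cap B_{j+1}=\emptyset\quad\Longrightarrow\quad h(c)\text{ is defined, misses }B_j,\text{ and is isotopic to }\phi(c).
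\end{equation}

\subsection{A short essential curve}

If all essential curves were long, then $h$ would be close to an isometry of $F_i$. We show that $F$ would then be the average of two other fiber systems.

\begin{theorem}\label{thm:short}
Every component of an extremal fiber system contains an essential simple closed curve that meets $O(N)$ tiles.
\end{theorem}

\begin{proof}
Let $\Delta\subset F_i$ be the graph dual to the normal disks. It misses the vertices, and its faces have at most nine sides. Lengths are measured in $\Delta$ and are preserved by $h$. Let $B$ consist of the nonparallel tiles of $(F_i)_+$. Let $Z$ be the union of the closed faces of $\Delta$ meeting $B_9$, and let $L=O(N)$ be its number of edges. Suppose for a contradiction that every essential cycle of $\Delta$ is longer than $2L$.

Then every loop in $Z$ is trivial in $F_i$. So the parallel region in $(F_i)_+$ has a unique essential component $W$, and case 2 of Lemma~\ref{lem:least} applies. Thus $h$ extends to an orientation-preserving homeomorphism $\hat h$ of $F_i$ with
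\[
M_i=F_i\times[0,1]\,/\,(x,1)\sim(\hat h(x),0),
\]
where $W\times[0,1]$ is part of $P$. We may take $\hat h$ smooth.

\emph{Step 1: a nearly shortest curve.}
Let $\gamma$ be a shortest homologically nontrivial cycle of $\Delta$, and let $\ell>2L$ be its length. The map $H_1(Z)\to H_1(F_i)$ vanishes. By duality, so does $H_1(F_i)\to H_1(Z,\partial Z)$, where $\partial Z$ is the frontier of $Z$. Hence $\gamma$ is homologous to a cycle in the graph $(\gamma\setminus\operatorname{int}Z)\cup\partial Z$. That graph therefore contains a nonseparating simple cycle $c_0$, of length at most $\ell+L<\frac32\ell$.

The cycle $c_0$ misses $B_9$. By \eqref{eq:push}, the cycles $c_j=h^j(c_0)$ are defined and lie in the interior of $W$ for $0\le j\le 8$.

\emph{Step 2: its homology class is invariant.}
By purity, $[c_1]-[c_0]=3y$ for some $y\in H_1(F_i;\Z)$. In the universal cover, $c_1-c_0$ lifts to the boundary of an integer function $\psi$ on the faces of $\Delta$. Deck transformations change $\psi$ by their intersection numbers with $3y$. For $k=0,1,2$, the boundary of $\lfloor(\psi+k)/3\rfloor$ therefore descends to a cycle in the class $y$.

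These three functions are monotone in $\psi$ and add up to $\psi$. So the lengths of the three cycles, counted with multiplicity, add up to at most that of $c_1-c_0$, which is less than $3\ell$. One of them is shorter than $\ell$, whence $y=0$.

\emph{Step 3: a function of small displacement.}
Let $\tilde F$ be the infinite cyclic cover of $F_i$ dual to $c_0$. By Step 2, $\hat h$ has a lift $\tilde h$ that commutes with the deck transformations, and each $c_j$ lifts to closed curves separating the two ends.

Consider an arc in a lift of $c_8$ that joins two consecutive lifts of $c_0$. Its projection closes up along at most half of $c_0$ to a homologically nontrivial loop. So the arc is longer than $\ell/4$. A lift of $c_8$ meeting four lifts of $c_0$ would contain six such arcs without common edges, which is impossible. It therefore lies strictly between two lifts of $c_0$ that are four steps apart.

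Let $f_0\colon\tilde F\to\R$ be the integer step function that increases by one across each lift of $c_0$, smoothed equivariantly in a thin neighborhood of these lifts. We arrange that the smoothing changes it by at most $\frac12$. Put $f_j=f_0\circ\tilde h^{-j}$. By the preceding paragraph, the values of $f_0-f_8$ lie in an interval of length $4$ before smoothing, and of length $6$ after it. Set
\[
f=\tfrac18(f_1+\dots+f_8),\qquad u=f\circ\tilde h-f=\tfrac18(f_0-f_8).
\]
The function $u$ descends to $F_i$, and changing the lift $\tilde h$ adds an arbitrary integer to it. We may thus assume $|u|\le\frac12+\frac38<1$. Let $V\subset W$ be a thin neighborhood of $c_0\cup\dots\cup c_8$ that contains the smoothing regions and no vertex. Away from $V$, both $f$ and $f\circ\tilde h$ are locally constant with values in $\frac18\Z$.

\emph{Step 4: two new fibers.}
Define maps $\Phi_\pm\colon M_i\to\R/\Z$ by
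\[
\Phi_\pm(x,s)=s\pm\bigl(f(x)+s\,u(x)\bigr).
\]
They respect the gluing, and $\partial_s\Phi_\pm=1\pm u>0$, so they are fibrations. Put $F_i^\pm=\Phi_\pm^{-1}(\pm\frac1{16})$, cooriented by $\partial_s$. These surfaces are connected, because the classes of $\Phi_\pm$ restrict to primitive classes on $F_i$.

The Euler characteristic of a surface positively transverse to $\partial_s$ is the value on it of the Euler class of the plane field normal to $\partial_s$. The classes of $F_i^+$ and $F_i^-$ add up to $2[F_i]$, so
\[
\chi(F_i^+)+\chi(F_i^-)=2\chi(F_i).
\]
By purity, neither surface has genus less than $g_i$. Hence both have genus $g_i$.

Over a point $x\notin V$, the surface $F_i^\pm$ has exactly $1\pm k(x)$ points, where
\[
k(x)=\lceil f(\tilde h x)-\tfrac1{16}\rceil-\lceil f(x)-\tfrac1{16}\rceil,
\]
and these points satisfy $\frac1{32}\le s\le\frac{31}{32}$. We are free to parametrize the interval so that $F_i\times[0,\frac{31}{32}]$ is a thin collar of $(F_i)_+$. We take this collar to miss the capping balls and to meet the edges of $T$ in vertical segments. Over $V$, the new surfaces lie in $V\times[0,1]\subset P$, which misses the capping balls and $T^{(1)}$.

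Replacing $F_i$ by $F_i^\pm$ thus gives fiber systems $F^\pm$ in $M$. In $F^\pm$, each vertex $x$ of $F_i$ is replaced by $1\pm k(x)$ vertices with the same sign. Therefore
\[
w(F^+)+w(F^-)=2w(F),\qquad z_{F^+}+z_{F^-}=2z_F .
\]
Both systems have least weight. A curve in $F_i$ crossing $c_0$ once has intersection number zero with $F$ and nonzero with $F^\pm$, so $z_{F^\pm}\ne z_F$. One of the two vectors is then longer than $z_F$, contradicting extremality.
\end{proof}

\subsection{Filling graphs and invariant curves}

\begin{lemma}\label{lem:dichotomy}
Every component $F_i$ of an extremal fiber system contains a short filling graph, or a short essential simple closed curve whose oriented isotopy class is fixed by $\phi$.
\end{lemma}

\begin{proof}
Let $B$ consist of the nonparallel tiles of $(F_i)_+$ and the tiles meeting the curve $a$ given by Theorem~\ref{thm:short}. Let $\cC_j$ be the set of isotopy classes of essential simple closed curves missing $B_j$. By \eqref{eq:push},
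\[
\cC_{j+1}\subseteq\cC_j,\qquad\phi(\cC_{j+1})\subseteq\cC_j .
\]
Each $\cC_j$ consists of all curves in the subsurface that it fills. Record two numbers for this subsurface: the maximal number of disjoint nonisotopic nonperipheral curves, and the number of annular components. Both are at most $3g_i$, and the pair decreases lexicographically under a strict inclusion. So $\cC_{j+1}=\cC_j$ for some $j$ bounded in terms of $g_i$. Then $\phi(\cC_j)\subseteq\cC_j$, and equality holds because $\phi$ preserves the two numbers.

Suppose that $B_j$ has an essential boundary curve $c$. It is short, and it is one of the classes in $\cC_j$ that are disjoint from all of $\cC_j$. These classes form a $\phi$-invariant system, so Theorem~\ref{thm:known}(3) shows that $\phi$ fixes $c$.

Otherwise the component of $B_j$ containing $a$ is the complement of disjoint disks. The sides of its tiles then cut $F_i$ into disks. Deleting sides between different disks until one disk remains gives a short filling graph.
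\end{proof}

\subsection{Removing the bundles}

\begin{proposition}\label{prop:bundles}
For all $g_1,\dots,g_r$ and $m$ we have $\cB(g_1,\dots,g_r;m)\preceq S^3$.
\end{proposition}

\begin{proof}
We use induction on $\sum_i(2g_i-1)$. The case $r=0$ is Proposition~\ref{prop:spheres}. Let $r\ge1$, let $T$ be a tame triangulation of a member $M$ of the class, and let $F$ be an extremal fiber system. By Lemmas~\ref{lem:graph}, \ref{lem:subdivide}, and~\ref{lem:operations}, it suffices to reach one of finitely many smaller classes by a bounded number of operations away from $T^{(1)}$. Lemma~\ref{lem:dichotomy} leaves two cases.

\emph{Case 1: some $F_i$ contains a short invariant curve $c$.}
Perform surgery on $c$ along the slope given by $F_i$. The curve lies on a torus $c\times S^1\subset M_i$ transverse to $F_i$, which induces the same slope. The surgery turns a neighborhood of this torus into the connected sum of two solid tori with meridian $c$. Its effect is therefore to compress every fiber along $c$, and then to remove two balls and glue their boundaries.

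If $c$ is nonseparating, $M_i$ becomes the connected sum of a bundle of genus $g_i-1$ and $S^2\times S^1$. If $c$ is separating, it becomes the connected sum of two bundles whose genera are positive and add up to $g_i$. The homology of each new fiber is a subquotient of that of $F_i$, so the new monodromies are trivial mod $3$. In both cases $\sum_i(2g_i-1)$ decreases.

\emph{Case 2: every $F_i$ contains a short filling graph.}
Remove thin regular neighborhoods of these graphs, and call the result $Y$. What remains of $F_i$ is a disk $D_i$. Its boundary divides the $i$th component of $\partial Y$ into two surfaces $R_i^+$ and $R_i^-$, each of genus $g_i$ with one boundary circle.

After $O(g_i)$ barycentric subdivisions, $R_i^-$ contains $g_i$ disjoint pairs of simplicial curves $\alpha_{ik},\beta_{ik}$, the curves of each pair crossing once. To find them, choose one pair as in the proof of Lemma~\ref{lem:operations}, remove a neighborhood of it, and repeat. On the closed surface they form the standard Heegaard diagram of $S^3$.

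Take a second copy $Y'$ of $Y$, and glue it to $Y$ by the identity along every $R_i^+$. Attach $2$-handles along the curves $\alpha_{ik}$ in $Y$ and along the copies of the curves $\beta_{ik}$ in $Y'$. Each boundary component is now a sphere. Cap it with a ball, and let $E_i$ be a disk spanning $\partial D_i$ in that ball. Call the closed manifold $M^*$.

The disks $D_i$, $D_i'$, and $E_i$ have a common boundary, and a regular neighborhood of their union is $S^3$ with three balls removed. Cut $M^*$ along the boundaries of these neighborhoods and along both copies of a splitting system of $M$, and cap with balls. Apart from copies of $S^3$, this leaves for each $i$ the manifold
\[
H_\alpha\cup(F_i\times I)\cup(F_i\times I)'\cup H_\beta ,
\]
where $H_\alpha$ and $H_\beta$ are the handlebodies with meridians $\alpha_{ik}$ and $\beta_{ik}$. The two products are mirror images of each other. So this manifold has the Heegaard diagram $(\alpha_{ik},\beta_{ik})_k$ and is $S^3$, whatever the monodromy was. Hence $M^*$ is a connected sum of copies of $S^2\times S^1$, whose number is bounded in terms of $r$ and $m$.
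\end{proof}

\section{Graph manifolds}\label{sec:graph}

A closed graph manifold need not be virtually fibered. By Theorem~\ref{thm:known}(2), this obstruction disappears once the manifold is cut along a single torus.

\begin{proposition}\label{prop:graph}
Let $M$ be closed and orientable, and suppose that each prime summand is a bundle or is plain. Then $M\preceq\cM'$ for a finite class $\cM'$ of closed orientable manifolds all of whose prime summands are virtually fibered.
\end{proposition}

\begin{proof}
Choose one torus $F_i$ in each plain summand $M_i$. In a circle bundle, take the vertical torus over a nonseparating curve. Otherwise take a JSJ torus. Given a tame triangulation $T$ of $M$, let $F$ be a normal surface system of this type with least weight.

All JSJ pieces of $M_i|F_i$ are products $\Sigma\times S^1$ with $\chi(\Sigma)<0$. So no component of $M_i|F_i$ is an $I$-bundle. Moreover, an incompressible annulus in $M_i|F_i$ that is not boundary-parallel is isotopic to a vertical annulus in one of these products.

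Let $G_i\subset F_i$ be the union of the $O(N)$ tiles that are nonparallel on at least one side. If $F_i\setminus G_i$ contains no essential curve, then $G_i$ contains a short filling graph, as in Lemma~\ref{lem:dichotomy}.

Suppose instead that an essential simple closed curve $c$ misses $G_i$. On each side, $c$ lies in an essential component of the parallel region, to which case 1 of Lemma~\ref{lem:least} must apply. Since $F_i$ is a torus, the essential boundary curves of these components are parallel to $c$. So $c$ is a circle fiber on both sides of $F_i$. This is impossible for a JSJ torus, and hence $M_i$ is a circle bundle. One of these boundary curves is then a short circle fiber in $F_i$. Its complement in $M_i$ is the product of a once-punctured surface with $S^1$, and the slope given by $F_i$ is the fiber slope. Surgery along this slope turns $M_i$ into $\#^{2g}(S^2\times S^1)$, where $g$ is the genus of the base.

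Perform these surgeries. If any tori remain, remove neighborhoods of their short filling graphs, and double the result along its boundary. Each remaining torus leaves a disk, which doubles to a sphere. Cutting along these spheres and both copies of a splitting system shows that the double is a connected sum of
\begin{compactitem}
\item the doubles of the components of $M_i|F_i$, for the remaining tori;
\item two copies of each summand of $M$ in which no torus was chosen;
\item a bounded number of copies of $S^2\times S^1$.
\end{compactitem}
Only finitely many manifolds arise in this way. By Theorem~\ref{thm:known}(2), each component of $M_i|F_i$ has a fibered finite cover, and the double of that cover is a fibered finite cover of its double. So all summands are virtually fibered. Lemmas~\ref{lem:graph}, \ref{lem:subdivide}, and~\ref{lem:operations} complete the proof.
\end{proof}

\begin{remark}
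Theorem~\ref{thm:main} transfers any upper bound from the sphere. If $t_N(S^3)\le e^{N\omega(N)}$ for a function $\omega\ge1$, then $t_N(M)\le e^{C'N\omega(CN)}$, with constants depending on $M$. However, covers and doubles multiply the number of tetrahedra. The method therefore does not decide whether the exponential growth rate, if finite, is the same for all $3$-manifolds.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ALSY} K. Adiprasito, M. Lackenby, J. Souto, and G. Yashfe, \emph{On graphs, homology bases, and triangulated homology spheres}, arXiv:2509.06275.

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves, and J. Manning, Doc. Math. \textbf{18} (2013).

\bibitem{ADJ} J. Ambj{\o}rn, B. Durhuus, and T. J\'onsson, \emph{Three-dimensional simplicial quantum gravity and generalized matrix models}, Modern Phys. Lett. A \textbf{6} (1991).

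\bibitem{AFW} M. Aschenbrenner, S. Friedl, and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{BP} B. Benedetti and M. Pavelka, \emph{2-LC triangulated manifolds are exponentially many}, Ann. Inst. Henri Poincar\'e D \textbf{11} (2024).

\bibitem{BZ} B. Benedetti and G. M. Ziegler, \emph{On locally constructible spheres and balls}, Acta Math. \textbf{206} (2011).

\bibitem{BCSZ} S. Boyer, M. Culler, P. B. Shalen, and X. Zhang, \emph{Characteristic subsurfaces and Dehn filling}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{CP} G. Chapuy and G. Perarnau, \emph{On the number of coloured triangulations of $d$-manifolds}, Discrete Comput. Geom. \textbf{65} (2021).

\bibitem{CEY} P. Collet, J.-P. Eckmann, and M. Younan, \emph{Trees of nuclei and bounds on the number of triangulations of the 3-ball}, Comm. Math. Phys. \textbf{325} (2014).

\bibitem{DJ} B. Durhuus and T. J\'onsson, \emph{Remarks on the entropy of 3-manifolds}, Nuclear Phys. B \textbf{445} (1995).

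\bibitem{DP} B. Durhuus and M. Pavelka, \emph{Counting triangulated 3-spheres, nuclei, and polyhedra}, arXiv:2611.16518.

\bibitem{Federer} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974).

\bibitem{Fried} D. Fried, \emph{The geometry of cross sections to flows}, Topology \textbf{21} (1982).

\bibitem{Gromov} M. Gromov, \emph{Spaces and questions}, Geom. Funct. Anal., Special Volume, Part I (2000).

\bibitem{HST} J. Hass, J. Snoeyink, and W. P. Thurston, \emph{The size of spanning disks for polygonal curves}, Discrete Comput. Geom. \textbf{29} (2003).

\bibitem{Hatcher} A. Hatcher, \emph{Notes on basic 3-manifold topology}, lecture notes, Cornell University.

\bibitem{Ivanov} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, American Mathematical Society, 1992.

\bibitem{KL} M. Kapovich and B. Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998).

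\bibitem{La09} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. \textbf{2} (2009).

\bibitem{La14} M. Lackenby, \emph{Core curves of triangulated solid tori}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem{LS} M. Lackenby and S. Schleimer, \emph{Recognising elliptic manifolds}, arXiv:2205.08802.

\bibitem{Matveev} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.

\bibitem{PW} P. Przytycki and D. T. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{Thurston} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339.

\bibitem{Tutte} W. T. Tutte, \emph{A census of planar triangulations}, Canad. J. Math. \textbf{14} (1962).

\bibitem{WY} S. Wang and F. Yu, \emph{Graph manifolds with non-empty boundary are covered by surface bundles}, Math. Proc. Cambridge Philos. Soc. \textbf{122} (1997).

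\end{thebibliography}

\end{document}
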